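\documentclass{amsart}

\usepackage[colorlinks=true,linkcolor=blue,urlcolor=blue,citecolor=blue]{hyperref}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem*{thm*}{Theorem}
\newtheorem{lem}{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Fl}{\mathbb{F}}
\newcommand{\Vb}{\mathbb{V}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\OO}{O}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\vol}{vol}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\gln}{\GL_n(\R)}
\newcommand{\On}{\OO_n(\R)}
\newcommand{\grass}{\mathbb{G}_{n,k}}
\newcommand{\jac}{\bigl|\det A|_g\bigr|}

\begin{document}

\title[Stochastic domination for $\gln$]{Stochastic domination and two-sided bounds for mean Lyapunov exponents on $\gln$}
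\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ be a random invertible real matrix with an orthogonally invariant law. We prove that the product of the $k$ largest moduli of its eigenvalues stochastically dominates the factor by which $A$ expands volume on a random $k$-plane, for every $k$ and in every dimension. We also prove a reverse inequality: the sum of the first $k$ mean exponents lies between the sum of the first $k$ random exponents and that sum plus $\log 2$. The proofs rest on a coupling constructed by row reduction of totally nonnegative matrices.
\end{abstract}

\maketitle

\section{Introduction and main result}

This paper compares the eigenvalues of one random matrix with the growth of a long product of independent copies of it. Let $\mu$ be a probability measure on $\gln$. We call $\mu$ \emph{orthogonally invariant} if it is preserved by $A\mapsto UA$ for all $U\in\On$. Under the condition
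\begin{equation}\label{eq:int}
\log^+\|A\|,\ \log^+\|A^{-1}\|\in L^1(\mu),
\end{equation}
products of independent matrices with law $\mu$ have Lyapunov exponents $r_1\geq\dots\geq r_n$, the \emph{random exponents}. List the eigenvalues of $A$ so that $|\lambda_1(A)|\geq\dots\geq|\lambda_n(A)|$. The integrals $\int\log|\lambda_i|\,d\mu$ are the \emph{mean exponents}.

Write $\grass$ for the Grassmannian of $k$-planes, $dg$ for its invariant probability measure, and $\jac$ for the factor by which $A$ multiplies volume on $g\in\grass$. If $\mu$ is orthogonally invariant and satisfies \eqref{eq:int}, then
\begin{equation}\label{eq:r}
\sum_{i=1}^k r_i=\int_{\gln}\int_{\grass}\log\jac\,dg\,d\mu(A);
\end{equation}
see \cite{DS} and \cite[Section 2]{ACSS}. The model for our results is the following theorem over $\C$, stated in this form in Paik \cite[Theorem 1.3]{P}.

\begin{thm*}[Dedieu--Shub \cite{DS}]
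For $A\in\GL_n(\C)$ and $\varphi$ nondecreasing,
$$
\int_{\mathrm U_n(\C)}\varphi\bigl(|\lambda_1(UA)\cdots\lambda_k(UA)|\bigr)\,dU\geq\int_{\grass(\C)}\varphi\bigl(\jac\bigr)\,dg .
$$
\end{thm*}

With $\varphi=\log$, this says that mean exponents dominate random ones. A real counterpart was asked for in \cite{DS} and \cite{BPSW}. Armentano, Chinta, Sahi and Shub \cite{ACSS} proved that, for orthogonally invariant $\mu$ satisfying \eqref{eq:int},
\begin{equation}\label{eq:acss}
\int_{\gln}\Bigl(\sum_{i=1}^k\log|\lambda_i(A)|\Bigr)^+d\mu(A)\geq\binom nk^{-1}\Bigl(\sum_{i=1}^kr_i\Bigr)^+ .
\end{equation}
We show that the complex theorem holds over $\R$ in full, for all nondecreasing functions and with no loss in the constant.

\begin{thm}\label{thm:main}
Let $\mu$ be any orthogonally invariant probability measure on $\gln$, and let $1\leq k\leq n$. Then for every $t>0$,
\begin{equation}\label{eq:tail}
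\mu\bigl\{A:|\lambda_1(A)\cdots\lambda_k(A)|>t\bigr\}\geq(\mu\times dg)\bigl\{(A,g):\jac>t\bigr\}.
\end{equation}
Equivalently,
\begin{equation}\label{eq:phi}
\int_{\gln}\varphi\bigl(|\lambda_1\cdots\lambda_k|\bigr)\,d\mu\geq\int_{\gln}\int_{\grass}\varphi\bigl(\jac\bigr)\,dg\,d\mu
\end{equation}
for every nondecreasing $\varphi$ for which both sides are defined. In the other direction,
\begin{equation}\label{eq:harm}
\int_{\gln}|\lambda_1\cdots\lambda_k|^{-1}\,d\mu\geq\frac12\int_{\gln}\int_{\grass}\jac^{-1}\,dg\,d\mu .
\end{equation}
\end{thm}

For the exponents we obtain bounds on both sides, independent of $n$, $k$ and $\mu$.

\begin{thm}\label{thm:exp}
If $\mu$ is orthogonally invariant and satisfies \eqref{eq:int}, then for $1\leq k\leq n$,
$$
\sum_{i=1}^kr_i\ \leq\ \int_{\gln}\sum_{i=1}^k\log|\lambda_i(A)|\,d\mu(A)\ \leq\ \sum_{i=1}^kr_i+\log2 .
$$
For $k<n$, the first inequality is an equality if and only if $\mu$-almost every $A$ is a scalar multiple of an orthogonal matrix.
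\end{thm}

In particular \eqref{eq:acss} holds with constant $1$. The upper bound shows that no larger constant is possible, even on $\SL_n(\R)$ when $k<n$. The factor $\frac12$ in \eqref{eq:harm} is sharp already for $n=2$. We do not determine the best constant that can replace $\log 2$.

Before \cite{ACSS}, the comparison of exponents was known for $n=2$, by \cite{DS} and Avila--Bochi \cite{AB}, and for $k=1$ on $\SL_n(\R)$ with an unspecified constant, by Rivin \cite{R}. The cases $\varphi(t)=t$ and $\varphi=\log$ of \eqref{eq:phi}, with $\SO_n(\R)$ in place of $\On$, are recorded as conjectures in \cite{P}. For odd $n$ we have $\On=\pm\SO_n(\R)$, so Theorem \ref{thm:main} contains both. For even $n$, invariance under $\SO_n(\R)$ does not imply \eqref{eq:tail}; see Section \ref{subsec:examples}.

\subsection{Motivation}
The program described in \cite{BPSW} and \cite{ACSS} seeks individual systems with large exponents inside a family, using random compositions as a guide. An inequality between means shows that such systems exist. Inequality \eqref{eq:tail} says how common they are: at each level $t$, it bounds their proportion from below by a quantity that depends only on singular values.

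The reverse inequality shows that the guide is accurate. By Theorem \ref{thm:exp}, each mean exponent is within $\log2$ of the corresponding random exponent. Moreover, a product $A_m\cdots A_1$ of independent matrices with law $\mu$ has an orthogonally invariant law, with random exponents $mr_i$. Hence
$$
\Bigl|\frac1m\,\E\log|\lambda_i(A_m\cdots A_1)|-r_i\Bigr|\leq\frac{\log2}{m}.
$$
This is a dimension-free rate, for the expectations, in the convergence studied by Reddy \cite{Re}.

\subsection{Outline of paper}
Section \ref{sec:reduction} deduces both theorems from two statements about the diagonal of the $QR$ decomposition: a coupling with the eigenvalues, and an estimate for the effect of sorting it. In Section \ref{sec:flags} we apply the coarea method of \cite{DS} and \cite{ACSS} to invariant flags with steps of dimension one and two. In Section \ref{sec:law} this leads to a formula for the law of the moduli of the eigenvalues, which reduces the coupling to a finite problem about permutations and matchings. That problem is the heart of the paper. We solve it in Section \ref{sec:tnn} by extending it from Vandermonde matrices to all totally nonnegative matrices, where induction becomes possible.

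Several tools in Sections \ref{sec:flags} and \ref{sec:law} are borrowed. Block triangular forms and Pfaffian expansions are standard for real Gaussian matrices; see Edelman \cite{E} and Sinclair \cite{S}. Eigenvalues were related to singular values by Ipsen--Kieburg \cite{IK} for real $2\times2$ matrices, and by Kieburg--K\"osters \cite{KK} for complex matrices of any size.

\section{Proof of Theorems \ref{thm:main} and \ref{thm:exp}}\label{sec:reduction}

Let $A$ have an orthogonally invariant law $\mu$, and let $V$ be an independent Haar element of $\On$. Write $AV=QR$, with $Q$ orthogonal and $R$ upper triangular with positive diagonal. Put
$$
\Lambda=\bigl(\log|\lambda_1(A)|,\dots,\log|\lambda_n(A)|\bigr),\qquad X=(\log R_{11},\dots,\log R_{nn}).
$$
For $x\in\R^n$, let $S_k(x)=x_1+\dots+x_k$, and let $T_k(x)$ be the sum of the $k$ largest coordinates. The span $g$ of the first $k$ columns of $V$ is uniform and independent of $A$, and
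\begin{equation}\label{eq:dict}
e^{S_k(\Lambda)}=|\lambda_1(A)\cdots\lambda_k(A)|,\qquad e^{S_k(X)}=\jac .
\end{equation}

\begin{thm}\label{thm:coupling}
Let $\kappa\in\{0,1\}$. There are random vectors $\Lambda'$ and $X'$ on a common probability space, with the laws of $\Lambda$ and $X$, such that almost surely
\begin{enumerate}
\item $S_k(\Lambda')\geq S_k(X')$ for all $k\equiv\kappa\pmod2$;
\item $S_k(\Lambda')\leq T_k(X')$ for all $k$, with equality for $k=n$.
\end{enumerate}
\end{thm}

Thus the domination holds jointly for all even $k$, and jointly for all odd $k$. It need not hold jointly for all $k$, as we show in Section \ref{subsec:examples}.

\begin{thm}\label{thm:sort}
For every symmetric Borel function $F\geq0$ on $\R^n$ and $1\leq k\leq n$,
$$
\E\bigl[F(X)\,e^{T_k(X)-S_k(X)}\bigr]\leq2\,\E F(X).
$$
\end{thm}

These two theorems are proved in Sections \ref{sec:law} and \ref{sec:tnn}.

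\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $\kappa\equiv k$ in Theorem \ref{thm:coupling}. Part (1) and \eqref{eq:dict} give \eqref{eq:tail} and \eqref{eq:phi}. Theorem \ref{thm:sort} with $F=e^{-T_k}$, followed by part (2), gives
$$
\E e^{-S_k(X)}\leq2\,\E e^{-T_k(X)}\leq2\,\E e^{-S_k(\Lambda)},
$$
which is \eqref{eq:harm}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:exp}]
By \eqref{eq:int} the vectors $\Lambda$ and $X$ are integrable, and by \eqref{eq:r} we have $\E S_k(X)=r_1+\dots+r_k$. Theorem \ref{thm:coupling} gives
$$
\E S_k(X)\leq\E S_k(\Lambda)\leq\E T_k(X).
$$
Theorem \ref{thm:sort} with $F=1$ and Jensen's inequality give $\E T_k(X)\leq\E S_k(X)+\log2$.

Suppose that $k<n$ and $\E S_k(X)=\E S_k(\Lambda)$. In the coupling with $\kappa\equiv k$, almost surely
$$
S_k(X')=S_k(\Lambda')\geq\tfrac kn S_n(\Lambda')=\tfrac knS_n(X').
$$
By Lemma \ref{lem:sym} below, permutations of the coordinates preserve the null sets of the law of $X$. So almost surely every sum of $k$ coordinates of $X$ is at least $\frac knS_n(X)$, which is the average of these sums. All the sums are then equal, and hence so are the coordinates. It follows that, for almost every $A$, we have $\|Av\|^n=|\det A|$ for almost every unit vector $v$. Such an $A$ is a multiple of an orthogonal matrix. The converse is immediate.
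\end{proof}

\section{Manifold of fixed flags}\label{sec:flags}

Fix block sizes $\nu_1,\nu_2,\dots$ with sum $n$. Let $L=\prod_s\OO_{\nu_s}(\R)$ be the group of block diagonal orthogonal matrices. Then $\Fl=\On/L$ is the manifold of flags with steps of dimensions $\nu_s$; let $F_0$ be the standard flag. We denote the diagonal blocks of $R$ by $R_s$, and those of $\psi\in L$ by $\psi_s$.

A matrix $B$ that fixes $F\in\Fl$ acts on the successive quotients of $F$. Let $\sigma(B,F)$ be the list of the spectra of these actions. Thus $\sigma(\psi R,F_0)$ lists the spectra of the $\psi_sR_s$.

\begin{lem}\label{lem:count}
Let $\psi$ be a Haar element of $L$, independent of $R$. For every Borel function $\phi\geq0$,
$$
\E\sum_{F\in\Fl:\,AF=F}\phi\bigl(\sigma(A,F)\bigr)=\E\Bigl[\phi\bigl(\sigma(\psi R,F_0)\bigr)\prod_{s<s'}\ \prod_{\lambda,\lambda'}\Bigl|1-\frac{\lambda'}{\lambda}\Bigr|\Bigr],
$$
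where $\lambda$ and $\lambda'$ run over the eigenvalues of $\psi_sR_s$ and $\psi_{s'}R_{s'}$ respectively.
\end{lem}

\begin{proof}
On the left we may replace $A$ by $UA$, with $U$ an independent Haar element of $\On$, and then fix $A$. Consider
$$
\Vb_A=\{(U,F)\in\On\times\Fl:UAF=F\}.
$$
If $F=VF_0$ and $AV=QR$, the fiber of $\Vb_A$ over $F$ consists of the matrices $U=V\psi Q^{-1}$ with $\psi\in L$. For these, $V^{-1}UAV=\psi R$.

We compute the Jacobian of the projection $\Vb_A\to\On$. Split the skew-symmetric matrices orthogonally as $\mathfrak l\oplus\mathfrak m$, where $\mathfrak l$ is the Lie algebra of $L$. Identify $\mathfrak m$ with $\mathfrak{gl}_n/\mathfrak p$, where $\mathfrak p$ consists of the block upper triangular matrices. Vary $\psi$ in $L$, and vary $V$ with $V^{-1}\dot V=\xi\in\mathfrak m$. Differentiating $AV=QR$ gives $Q^{-1}\dot Q\equiv R\xi R^{-1}$ modulo $\mathfrak p$. Also
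$$
V^{-1}\dot UU^{-1}V=\dot\psi\psi^{-1}+\xi-\psi Q^{-1}\dot Q\psi^{-1}.
$$
The differential is therefore block triangular, with diagonal blocks $\Id$ on $\mathfrak l$ and $\Id-\Ad(\psi R)$ on $\mathfrak{gl}_n/\mathfrak p$. The eigenvalues of $\Ad(\psi R)$ on this quotient are the ratios $\lambda'/\lambda$ in the statement. The lemma follows from the area formula. No constant appears, since $\vol\On=\vol\Fl\cdot\vol L$.
\end{proof}

We next study a block of size two. Let $B\in\GL_2(\R)$ have singular values $re^{\pm\tau}$ with $\tau>0$, and let $\psi$ be a Haar element of $\OO_2(\R)$. Let $(b,b')$ be the diagonal of the triangular factor of $B\psi$, and put $q=b/b'$. Then $bb'=r^2$, and
$$
q=\|B\psi e_1\|^2/r^2=\cosh2\tau+\sinh2\tau\cos\beta
$$
with $\beta$ a uniform angle. So the law of $q$, on $(e^{-2\tau},e^{2\tau})$, is
\begin{equation}\label{eq:q}
\frac{dq}{\pi\sqrt{P(q)}},\qquad P(q)=(q-e^{-2\tau})(e^{2\tau}-q)=q\,(2\cosh2\tau-q-q^{-1}).
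\end{equation}

\begin{lem}\label{lem:two}
Let $N$ be the event that $\psi B$ has nonreal eigenvalues $re^{\pm i\theta}$, $0<\theta<\pi$. For every integer $d\geq1$,
$$
\E\Bigl[\one_N\frac{\sin d\theta}{\sin\theta}\Bigr]=\begin{cases}\E\bigl[\one_{q<1}\,q^{(d-1)/2}\bigr]&\text{if $d$ is odd},\\0&\text{if $d$ is even}.\end{cases}
$$
\end{lem}

\begin{proof}
The event $N$ requires $\det\psi B>0$, which has probability $\frac12$. In that case the trace is $2r\cosh\tau\cos\beta$ with $\beta$ uniform, so $\cos\theta=\cosh\tau\cos\beta$. The left side therefore equals
$$
\frac1{2\pi}\operatorname{Im}\int_0^\pi\frac{e^{id\theta}}{\sqrt{\cosh^2\tau-\cos^2\theta}}\,d\theta .
$$
For even $d$ it vanishes, by the substitution $\theta\mapsto\pi-\theta$.

Let $d$ be odd. On the unit disc slit along $[e^{-2\tau},1]$, take the branch of $\sqrt P$ that is positive on the upper side of the slit. It is negative on the lower side, and at $z=e^{2i\theta}$ it equals $2e^{i\theta}\sqrt{\cosh^2\tau-\cos^2\theta}$. Contracting the circle onto the slit, we find that the integral is
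$$
\frac1i\int_{|z|=1}\frac{z^{(d-1)/2}}{\sqrt{P(z)}}\,dz=2i\int_{e^{-2\tau}}^1\frac{q^{(d-1)/2}}{\sqrt{P(q)}}\,dq .
$$
Now compare with \eqref{eq:q}.
\end{proof}

Multiplying $AV$ on the right by an independent Haar element $\psi$ of $L$ does not change its law, and replaces each $R_s$ by the triangular factor of $R_s\psi_s$. Consequently:
\begin{itemize}
\item[($*$)] Given the singular values of all the blocks $R_s$, the ratios $q_s$ of the diagonal entries of the $2\times2$ blocks are independent. Each has the law \eqref{eq:q}, or equals $1$ if the two singular values of its block coincide.
\end{itemize}

The next lemma is Harish-Chandra's symmetry of the Abel transform, see \cite{He}. Put $\delta=(n-1,n-2,\dots,0)$.

\begin{lem}\label{lem:sym}
The law of $X$ is $e^{\langle\delta,x\rangle}d\eta(x)$, where the measure $\eta$ is invariant under permutations of the coordinates.
\end{lem}

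\begin{proof}
Apply ($*$) with one block of size two, in positions $i$ and $i+1$, and all other blocks of size one. The conditioning fixes $x_i+x_{i+1}$ and the other coordinates, and $q=e^{x_i-x_{i+1}}$. The law \eqref{eq:q} is $q^{1/2}$ times a measure invariant under $q\mapsto1/q$. Also $e^{\langle\delta,x\rangle}$ is $q^{1/2}$ times a function of the fixed quantities. So $\eta$ is invariant under each transposition $(i,i+1)$.
\end{proof}

\section{Proof of Theorems \ref{thm:coupling} and \ref{thm:sort}}\label{sec:law}

\subsection{Permutations and matchings}
Let $J$ be a set of $m$ integers. Let $f$ be an $m\times m$ matrix with columns indexed by $J$ in increasing order; we regard its rows $f_1,\dots,f_m$ as functions on $J$. For a bijection $w:\{1,\dots,m\}\to J$, put
$$
W(f,w)=\prod_{i=1}^mf_i(w(i)).
$$
A \emph{matching} $M$ is a set of disjoint pairs of elements of $J$, which need not cover $J$. Let $j_1<\dots<j_p$ be the unmatched elements, so that $p\equiv m\pmod 2$. In the exterior algebra of $\R^m$ define, for $1\leq t\leq p$ and for each pair $j<j'$ of $M$,
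\begin{equation}\label{eq:forms}
\alpha_t=\sum_{i\equiv t\ (\mathrm{mod}\ 2)}f_i(j_t)\,e_i,\qquad
\omega_{jj'}=\sum_{\substack{i<i'\\ i'-i\text{ odd}}}f_i(j')f_{i'}(j)\,e_i\wedge e_{i'} .
\end{equation}
Define the number $Z(f,M)$ by
$$
\alpha_1\wedge\dots\wedge\alpha_p\wedge\bigwedge_{\{j,j'\}\in M}\omega_{jj'}=Z(f,M)\,e_1\wedge\dots\wedge e_m .
$$
For $m=0$ set $W=Z=1$. Expanding the product shows that $Z(f,M)$ is a linear combination of the $W(f,w)$, with coefficients independent of $f$. In particular it is linear in each row.

Let $C=\{x\in\R^n:x_1>\dots>x_n\}$. For $x\in C$, let $f^x$ be the Vandermonde matrix $f^x_i(j)=e^{(n-i)x_j}$, and let $x_w=(x_{w(1)},\dots,x_{w(n)})$. Let $x^M$ be obtained from $x$ by replacing both coordinates of each pair in $M$ by their mean, and then sorting in decreasing order.

\begin{lem}\label{lem:law}
Suppose that $\mu$ is absolutely continuous. For every bounded Borel function $\Phi\geq0$,
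\begin{align}
\E\Phi(X)&=\int_C\sum_wW(f^x,w)\,\Phi(x_w)\,d\eta(x),\label{eq:lawX}\\
\E\Phi(\Lambda)&=\int_C\sum_MZ(f^x,M)\,\Phi(x^M)\,d\eta(x).\label{eq:lawL}
\end{align}
\end{lem}

\begin{proof}
The coordinates of $X$ are almost surely distinct, so \eqref{eq:lawX} restates Lemma \ref{lem:sym}. It shows that each $W(f^x,w)$, and hence each $Z(f^x,M)$, is $\eta$-integrable on $C$.

Write $n=p+2l$, and take $p$ blocks of size one followed by $l$ blocks of size two. Almost surely $A$ has distinct eigenvalues and each $2\times2$ block of $R$ has distinct singular values. Consider the flags fixed by $A$ whose two-dimensional quotients all have nonreal spectrum. There are $p!\,l!$ of them on the event $E_p$ that $A$ has exactly $p$ real eigenvalues, and none otherwise. Lemma \ref{lem:count} gives
\begin{equation}\label{eq:step1}
p!\,l!\;\E\bigl[\one_{E_p}\Phi(\Lambda)\bigr]=\E\bigl[\Phi(\bar X)\,D^{-1}\,\one_N\,\Delta\bigr].
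\end{equation}
Here $\bar X$ is $X$ averaged within blocks and sorted, and $N$ is the event that all $2\times2$ blocks $\psi_sR_s$ have nonreal spectrum. The factor $\Delta$ is the product of the distances between eigenvalues in different blocks, and
$$
D=\prod_s(\det R_s)^{n-\nu_1-\dots-\nu_s}.
$$
Both $\bar X$ and $D$ are measurable with respect to the $\sigma$-field $\mathcal G$ generated by the singular values of the blocks.

On $N$, denote the real eigenvalues of $\psi R$ by $\varepsilon_ta_t$, with $a_1>\dots>a_p>0$ and $\varepsilon_t=\pm1$. Denote the others by $\zeta_s,\bar\zeta_s$, where $s$ now runs over the $2\times2$ blocks. Put $\gamma(\lambda)=\sum_i\lambda^{n-i}e_i$. In the Vandermonde product of the eigenvalues, the differences between real eigenvalues contribute the sign $\prod_t\varepsilon_t^{p-t}$. The differences between a nonreal block and any other block have positive product. Hence
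\begin{equation}\label{eq:vdm}
\Delta\,e_1\wedge\dots\wedge e_n=\bigwedge_{t=1}^p\varepsilon_t^{p-t}\gamma(\varepsilon_ta_t)\wedge\bigwedge_s\frac{\gamma(\zeta_s)\wedge\gamma(\bar\zeta_s)}{\zeta_s-\bar\zeta_s}.
\end{equation}

Given $\mathcal G$, the spectra of the blocks are independent, so we may average the factors separately. Since $p\equiv n\pmod 2$, averaging over $\varepsilon_t$ turns the $t$-th factor into $\sum_{i\equiv t}a_t^{n-i}e_i$. For a $2\times2$ block, let $r$ and $\theta$ be the modulus and argument of $\zeta_s$. The coefficient of $e_i\wedge e_{i'}$ in its factor, for $d=i'-i>0$, is $r^{2n-i-i'-1}\sin (d\theta)/\sin\theta$. Multiply this by the indicator that the block is nonreal. By Lemma \ref{lem:two} and ($*$), the conditional expectation is zero for even $d$, and for odd $d$ it equals that of
$$
\one_{q_s<1}\,r^{2n-i-i'-1}q_s^{(d-1)/2}=\one_{b_s<b_s'}\;b_s^{-1}\;b_s^{\,n-i}(b_s')^{n-i'},
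$$
where $(b_s,b_s')$ is the diagonal of $R_s$.

These are the forms \eqref{eq:forms}, with an extra factor $\one_{b_s<b'_s}b_s^{-1}$ for each $2\times2$ block. Write $X=x_w$ with $x\in C$, and let $M_w$ consist of the pairs $\{w(p+2s-1),w(p+2s)\}$, $1\leq s\leq l$. By the independence in ($*$),
$$
\E[\one_N\Delta\mid\mathcal G]=\E\Bigl[Z(f^x,M_w)\prod_s\one_{b_s<b_s'}b_s^{-1}\Bigm|\mathcal G\Bigr].
$$
Substitute this into \eqref{eq:step1}. Since $D\prod_sb_s=e^{\langle\delta,X\rangle}$, Lemma \ref{lem:sym} turns the right side into
$$
\int_C\sum_wZ(f^x,M_w)\,\Phi(x^{M_w})\,d\eta(x),
$$
the sum being over those $w$ for which $x_w$ increases within each $2\times2$ block. Every matching with $l$ pairs arises from exactly $p!\,l!$ such $w$. Dividing by $p!\,l!$ and summing over $p$ gives \eqref{eq:lawL}.
\end{proof}

\subsection{The coupling}
Fix $\kappa\in\{0,1\}$. Call a bijection $w$ and a matching $M$ \emph{compatible} if each pair $j<j'$ of $M$ satisfies one of the following:
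\begin{itemize}
\item $j'$ comes before $j$ in the list $w(1),\dots,w(m)$;
\item $j=w(i)$ and $j'=w(i+1)$ for some $i\not\equiv\kappa\pmod2$.
\end{itemize}
A \emph{plan} for $f$ is a function $\pi(w,M)\geq0$ that vanishes unless $w$ and $M$ are compatible, and satisfies
$$
\sum_M\pi(w,M)=W(f,w),\qquad\sum_w\pi(w,M)=Z(f,M).
$$
Recall that a matrix is \emph{totally nonnegative} if all of its minors are nonnegative.

\begin{thm}\label{thm:plan}
Every totally nonnegative square matrix has a plan.
\end{thm}

We prove this in the next section. The construction uses finitely many arithmetic operations and case distinctions, so the plan is a Borel function of the matrix.

\begin{proof}[Proof of Theorem \ref{thm:coupling}]
Suppose first that $\mu$ is absolutely continuous. For $x\in C$ the minors of $f^x$ are generalized Vandermonde determinants, which are positive. So $f^x$ has a plan $\pi_x$. Give the triples $(x,w,M)$ the measure $\pi_x(w,M)\,d\eta(x)$, and set $X'=x_w$ and $\Lambda'=x^M$. By Lemma \ref{lem:law}, this is a probability measure and $X'$, $\Lambda'$ have the required laws.

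Let $k\equiv\kappa$ and $K=\{w(1),\dots,w(k)\}$. By compatibility, if $K$ contains exactly one member of a pair $j<j'$ of $M$, that member is $j'$, and $x_{j'}<x_j$. So averaging over the pairs does not decrease the sum of the coordinates indexed by $K$. After averaging, that sum is at most $S_k(x^M)$. This proves (1). Averaging preserves the total sum and does not increase the convex symmetric function $T_k$, which proves (2).

For general $\mu$, take random matrices $G_m\to\Id$ that have densities and are independent of $A$. The law of $AG_m$ is orthogonally invariant and absolutely continuous. The corresponding laws of $\Lambda$ and $X$ converge weakly to those for $\mu$, so the couplings form a tight sequence. Conditions (1) and (2) define a closed subset of $\R^n\times\R^n$, so any limit point is a coupling of the required kind.
\end{proof}

\subsection{The effect of sorting}
For $a_1,\dots,a_n>0$, a set $H$ of indices, and a multiset $E$ of $|H|$ exponents, let $[E]_H$ be the permanent of the matrix $(a_j^e)_{e\in E,\,j\in H}$. Muirhead's inequality \cite[Theorem 45]{HLP} states that $[E]_H\leq[E']_H$ if $E'$ majorizes $E$. Majorization means that the total sums agree and, for each $j$, no $j$ entries of $E$ have a greater sum than the $j$ largest of $E'$. Equivalently, the total sums agree and no $j$ entries of $E$ have a smaller sum than the $j$ smallest of $E'$.

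\begin{proof}[Proof of Theorem \ref{thm:sort}]
We may assume $k<n$. Put $a_j=e^{x_j}$ and $a^w=\prod_ia_{w(i)}^{n-i}$, and let $H$ index the $k$ largest coordinates of $x$. Symmetrizing by Lemma \ref{lem:sym}, it suffices to prove
\begin{equation}\label{eq:per}
\sum_wa^w\,\frac{\prod_{j\in H}a_j}{a_{w(1)}\cdots a_{w(k)}}\leq2\sum_wa^w .
\end{equation}
In $a^w/(a_{w(1)}\cdots a_{w(k)})$, position $k$ has exponent $n-k-1$. The other positions have the exponents in $I=\{0,\dots,n-2\}$, once each.

The terms on the left of \eqref{eq:per} with $w(k)\in H$ therefore add up to
$$
\sum_{E\subset I,\ |E|=k-1}\bigl[(E+1)\sqcup\{n-k\}\bigr]_H\,[I\setminus E]_{H^c}.
$$
The set $E\cup\{n-1\}$ majorizes $(E+1)\sqcup\{n-k\}$. Indeed, the totals agree. Write $E=\{c_1>c_2>\cdots\}$. The $j$ largest entries of the second multiset have sum $c_1+\dots+c_{j-1}$ plus either $c_j+j$ or $n-k+j-1$, and both of these are at most $n-1$. By Muirhead's inequality the displayed sum is at most
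$$
\sum_E\bigl[E\cup\{n-1\}\bigr]_H\,[I\setminus E]_{H^c}=\sum_{w(1)\in H}a^w .
$$

The terms with $w(k)\notin H$ add up to
$$
\sum_{E\subset I,\ |E|=n-k-1}\bigl[(I\setminus E)+1\bigr]_H\,\bigl[E\sqcup\{n-k-1\}\bigr]_{H^c}.
$$
Here $(E+1)\cup\{0\}$ majorizes $E\sqcup\{n-k-1\}$. Again the totals agree. Write $E=\{c_1<c_2<\cdots\}$. The $j$ smallest entries of the second multiset have sum $c_1+\dots+c_{j-1}$ plus either $c_j$ or $n-k-1$, and both of these are at least $j-1$. So these terms contribute at most $\sum_{w(n)\notin H}a^w$. Adding the two bounds gives \eqref{eq:per}.
\end{proof}

\section{Proof of Theorem \ref{thm:plan}}\label{sec:tnn}

Since $W$ and $Z$ are linear in each row, the existence of a plan is unaffected by multiplying a row by a positive number. Likewise, if expanding some rows of $f$ by linearity produces matrices that all have plans, the sum of those plans is a plan for $f$. If $W(f,w)=0$ for all $w$, as happens when $f$ has a zero row or column, then $Z(f,M)=0$ for all $M$ and $\pi=0$ is a plan.

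We first give three situations in which a plan can be built from plans for smaller matrices. We then expand any totally nonnegative matrix into matrices of these kinds.

\subsection{Reduction rules}

\begin{lem}\label{lem:triple}
Suppose that $f_i=f_{i+2}$, and that $f_i$ and $f_{i+1}$ have nonnegative entries. Let $\hat f$ be $f$ with rows $i$ and $i+1$ deleted. If all $(m-2)\times(m-2)$ submatrices of $\hat f$ have plans, then so does $f$.
\end{lem}

\begin{proof}
Write $h=f_i=f_{i+2}$ and $u=f_{i+1}$. Let $\hat f^{jj'}$ be $\hat f$ with columns $j$ and $j'$ deleted. We claim that
\begin{equation}\label{eq:triple}
Z(f,M)=\sum_{\{j,j'\}\in M}\bigl(h(j)u(j')+h(j')u(j)\bigr)\,Z\bigl(\hat f^{jj'},M\setminus\{\{j,j'\}\}\bigr).
\end{equation}
Replace the basis vector $e_{i+2}$ by $\hat e=e_i+e_{i+2}$, which does not change the top form. In \eqref{eq:forms}, the vectors $e_i$ and $e_{i+2}$ occur only in the combination $\hat e$, except in the terms
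\begin{multline*}
h(j')u(j)\,e_i\wedge e_{i+1}+u(j')h(j)\,e_{i+1}\wedge e_{i+2}\\
=\bigl(h(j)u(j')+h(j')u(j)\bigr)\,e_i\wedge e_{i+1}+u(j')h(j)\,e_{i+1}\wedge\hat e
\end{multline*}
of $\omega_{jj'}$. In the new basis, $e_i$ must therefore be supplied by one of the $\omega_{jj'}$, together with $e_{i+1}$. In the other factors we may then set $e_i=e_{i+1}=0$. They become the forms \eqref{eq:forms} for $\hat f^{jj'}$, because deleting two adjacent rows preserves the order and parity of the other rows. This proves \eqref{eq:triple}.

Let $i_*$ be the element of $\{i,i+1\}$ with $i_*\not\equiv\kappa$. For either value of $i_*$, the rows $i_*$ and $i_*+1$ are $h$ and $u$ in some order, and deleting them leaves $\hat f$. Choose plans $\pi^{jj'}$ for the matrices $\hat f^{jj'}$. Given $w$, put $\{j,j'\}=\{w(i_*),w(i_*+1)\}$, and let $\hat w$ be the list $w$ with these two entries removed. Define
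$$
\pi(w,M)=f_{i_*}(w(i_*))\,f_{i_*+1}(w(i_*+1))\;\pi^{jj'}\bigl(\hat w,M\setminus\{\{j,j'\}\}\bigr)
$$
if $\{j,j'\}\in M$, and $\pi(w,M)=0$ otherwise. The sum over $M$ is $W(f,w)$. By \eqref{eq:triple}, the sum over $w$ is $Z(f,M)$.

It remains to check compatibility. The new pair occupies positions $i_*$ and $i_*+1$, where both orders are allowed. Its insertion preserves the order of the other entries and the parity of their positions. It cannot separate entries of $\hat w$ in positions $i_0$ and $i_0+1$ with $i_0\not\equiv\kappa$, since that would require $i_*=i_0+1\equiv\kappa$.
\end{proof}

Let $v=\max J$ index the last column. Let $\one_v$ be the row with entry $1$ in that column and $0$ elsewhere.

\begin{lem}\label{lem:end}
The matrix $f$ has a plan in each of the following cases.
\begin{enumerate}
\item $f_m=\one_v$, the other rows vanish at $v$, and the matrix obtained by deleting row $m$ and column $v$ has a plan.
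\item $f_{m-1}=\one_v$, the other rows vanish at $v$, the row $f_m$ is nonnegative, and all $(m-2)\times(m-2)$ submatrices of the first $m-2$ rows have plans.
\end{enumerate}
\end{lem}

\begin{proof}
If $v$ is unmatched then $v=j_p$; recall that $p\equiv m\pmod2$.

In case (1), $\alpha_p=e_m$ when $v$ is unmatched, and $\omega_{jv}=0$ when $v$ is paired with $j$. So $Z(f,M)$ equals the value for the smaller matrix when $v$ is unmatched, and is zero otherwise. Also $W(f,w)=0$ unless $w(m)=v$. A plan for the smaller matrix gives one for $f$ by appending $v$ to the list and leaving it unmatched.

In case (2), $\alpha_p=0$ when $v$ is unmatched, and $\omega_{jv}=f_m(j)\,e_{m-1}\wedge e_m$ when $v$ is paired with $j$. Let $\hat f^{jv}$ consist of the first $m-2$ rows without columns $j$ and $v$. Then $Z(f,M)$ is zero in the first event, and is $f_m(j)\,Z(\hat f^{jv},M\setminus\{\{j,v\}\})$ in the second. Also $W(f,w)=0$ unless $w(m-1)=v$. For each $j\neq v$, take a plan for $\hat f^{jv}$, append $v,j$ to the list in this order, add the pair $\{j,v\}$ to the matching, and multiply by $f_m(j)$. The sum over $j$ has the correct marginals. The new pair is allowed because its larger element $v$ comes first.
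\end{proof}

\subsection{Totally nonnegative matrices}
Deleting rows or columns, or repeating a row next to itself, preserves total nonnegativity. We also need Whitney's reduction theorem \cite{W}; see also \cite[Chapter 2]{FJ}. We state it with the usual orders of rows and columns both reversed.

\begin{thm*}[Whitney]
Let $f$ be a totally nonnegative rectangular matrix with last column $v$. Suppose that $f_i(v)=0$ for $i<c$ and that $f_c(v)=f_{c+1}(v)=1$. Then replacing $f_c$ by $f_c-f_{c+1}$ gives a totally nonnegative matrix.
\end{thm*}

\begin{proof}[Proof of Theorem \ref{thm:plan}]
We use induction on $m$, the case $m=0$ being trivial. We may assume that $f$ has no zero row or column. If $i<i'$, $f_i(v)>0$ and $f_{i'}(v)=0$, then the $2\times2$ minors involving column $v$ force $f_{i'}=0$. So the rows that do not vanish at $v$ form a final segment $f_c,\dots,f_m$. Scale them so that each has last entry $1$.

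Put $h=f_c$. Call $h$ \emph{double} if $c<m$ and $f_{c+1}=h$, and \emph{single} otherwise. Set $\ell(f)=m-c$ if $h$ is double and $\ell(f)=m-c+1$ if $h$ is single. For fixed $m$ we use a second induction, on $\ell(f)\geq1$. In the expansions below we display only consecutive rows starting with row $c$.

\emph{Suppose that $\ell(f)=1$.} Then $f$ ends with $(h)$ or $(h,h)$. Write $h=\one_v+u$, so that $u\geq0$ and $u(v)=0$, and expand. The terms $(u)$ and $(u,u)$ have a zero column, and $W$ vanishes identically for $(\one_v,\one_v)$. Lemma \ref{lem:end}(1) applies to $(\one_v)$ and $(u,\one_v)$, and Lemma \ref{lem:end}(2) applies to $(\one_v,u)$. In each case the smaller matrices are submatrices of $f$, so they have plans by the induction on $m$.

\emph{Suppose that $\ell(f)\geq2$.} Let $h'=f_{c+1}$ if $h$ is single, and $h'=f_{c+2}$ if $h$ is double. Put $u=h-h'$, so that $u(v)=0$. In these two cases respectively, linearity gives the expansions
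\begin{align*}
(h,h')&\longrightarrow(u,h')+(h',h'),\\
(h,h,h')&\longrightarrow(u,u,h')+(u,h',h')+(h',h,h').
\end{align*}
Every matrix on the right other than $(h',h,h')$ is totally nonnegative. Indeed, each arises from $f$ by deleting rows, applying Whitney's theorem to $(h,h')$, and repeating rows. Each of these matrices has a zero row or column, or else a smaller value of $\ell$. So each has a plan.

The remaining matrix $(h',h,h')$ need not be totally nonnegative, but Lemma \ref{lem:triple} applies to it. Deleting its rows $c$ and $c+1$ leaves a submatrix of $f$, whose square submatrices have plans by the induction on $m$. Thus every term has a plan, and so does $f$.
\end{proof}

\subsection{Examples}\label{subsec:examples}
We end with three examples that mark the limits of the results. In each, $\mu$ is the law of $UA_0$ with $A_0$ fixed and $U$ Haar distributed.

\subsubsection*{The case $n=2$: the factor $\frac12$ is sharp}
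Let $A_0=\diag(s,s^{-1})$ with $s\to\infty$, and let $U\in\OO_2(\R)$. For a uniform unit vector $y$,
$$
\E\|A_0y\|^{-1}=\frac2\pi\int_0^{\pi/2}\frac{d\beta}{\sqrt{s^2\cos^2\beta+s^{-2}\sin^2\beta}}\sim\frac{4\log s}{\pi s}.
$$
The trace of $UA_0$ is $(s\pm s^{-1})\cos\beta$ with $\beta$ uniform. Since $|\lambda_2|\leq1\leq|\lambda_1|$, the number $|\lambda_1|$ differs from the absolute value of the trace by at most $1$, and $\E|\lambda_1|^{-1}\sim2\log s/(\pi s)$. So the two sides of \eqref{eq:harm} are asymptotically equal for $k=1$.

\medskip
The other two examples use a first-order expansion. Let $Y$ be symmetric, and let $u\in\C^n$ be a unit eigenvector for a simple eigenvalue of an orthogonal matrix $U$. As $\tau\downarrow0$, the corresponding eigenvalue of $Ue^{\tau Y}$ has logarithmic modulus $\tau\langle Yu,u\rangle+o(\tau)$.

\subsubsection*{The case of even $n$: rotations are not enough}
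Take $U\in\SO_n(\R)$ and $A_0=e^{\tau Y}$ with $Y=\diag(1,0,\dots,0)$. Almost surely all eigenvalues of $U$ are simple and nonreal. Each unit eigenvector $u$ is then orthogonal to $\bar u$, so $\langle Yu,u\rangle=|u_1|^2\leq\frac12$. Hence the probability that $\log|\lambda_1|>\frac34\tau$ tends to $0$. The probability that $\log\|A_0y\|>\frac34\tau$ tends to the probability that $y_1^2>\frac34$, which is positive. So \eqref{eq:tail} fails for $k=1$ and small $\tau$.

\subsubsection*{The case $n=3$: the parity condition is needed}
Take $U\in\OO_3(\R)$ and $A_0=e^{\tau Y}$ with $Y=\diag(1,0,-1)$. The coordinates of $\Lambda$ and of $X$ sum to zero. A coupling satisfying Theorem \ref{thm:coupling}(1) for both $k=1$ and $k=2$ would therefore have $\Lambda'_1-\Lambda'_3\geq X'_1-X'_3$.

Almost surely $U$ has one real eigenvalue and a nonreal pair. So the coordinates of $\Lambda/\tau$ tend to $z,-z/2,-z/2$ in some order, with $|z|\leq1$. Thus the probability that $\Lambda_1-\Lambda_3>\frac74\tau$ tends to $0$. On the other hand, $X_i/\tau\to\langle YVe_i,Ve_i\rangle$. So the probability that $X_1-X_3>\frac74\tau$ stays bounded away from $0$. For small $\tau$ no such coupling exists.

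\end{document}
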